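\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[On self-similar solutions of the Benjamin--Ono equation]{On self-similar solutions of the Benjamin--Ono equation and their initial traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 35Q15, 35C06, 37K15}
\keywords{Benjamin--Ono equation, self-similar solution, nonlocal Riemann--Hilbert problem, asymptotic expansion}

\begin{abstract}
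We consider self-similar solutions of the Benjamin--Ono equation with bounded profile. We prove that nontrivial solutions of this type exist, and we determine which initial traces they can have. Away from the origin the trace equals $b_\pm/x$ for $\pm x>0$, and a pair $b_+<b_-$ occurs if and only if it satisfies an explicit inequality. At the origin the mass diverges logarithmically, so that no nonzero combination of the Dirac delta and the Cauchy principal value is attained. The profiles are obtained, without any smallness assumption, by prescribing scale-invariant data in a nonlocal Riemann--Hilbert problem, which also gives their asymptotics.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Benjamin--Ono (BO) equation \cite{Ben,Ono}
\begin{equation}\label{BO}
u_t=\partial_x\big(|D|u-u^2\big),\qquad t>0,\ x\in\R .
\end{equation}
Here $|D|$ is the Fourier multiplier with symbol $|\xi|$. It maps test functions to functions of size $O(x^{-2})$, so it is defined on $L^\infty(\R)$ by duality. The equation is invariant under $u\mapsto\rho u(\rho^2t,\rho x)$, and the critical Sobolev exponent is $-1/2$. Global well-posedness was proved in $H^1(\R)$ in \cite{Tao}, in $L^2(\R)$ in \cite{IoKe}, and in the whole subcritical range in \cite{KLV}. The explicit formula of \cite{Ger} has recently led to a proof of soliton resolution \cite{GGM1}. These results do not cover the solutions fixed by the scaling, which have the form
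\begin{equation}\label{self}
u(t,x)=t^{-1/2}U(xt^{-1/2}).
\end{equation}
Such a function solves \eqref{BO} precisely when, for some $\gamma\in\R$,
\begin{equation}\label{prof}
|D|U+\tfrac12\,yU-U^2=\tfrac12\gamma,\qquad y\in\R .
\end{equation}
By a \emph{profile} we mean a real function $U\in L^\infty(\R)$ that satisfies \eqref{prof} in the sense of distributions. Boundedness is the natural requirement, because already the solutions of the linearized equation oscillate without decay as $y\to-\infty$.

For the modified Korteweg--de Vries (mKdV) equation, the counterpart of \eqref{prof} is the second Painlev\'e equation, whose solutions govern the long-time behavior in the self-similar region \cite{DZ}. Dunst and Kokocki \cite{DK} showed that in the defocusing case every datum $a\delta+b\,\mathrm{p.v.}(1/x)$ with $|b|<1$ is the initial trace of a self-similar solution; see also \cite{CCV} for small data. They do not solve the Cauchy problem directly. They choose the data of a Riemann--Hilbert (RH) problem, and then identify the trace from the $1/y$ term and the total integral of the resulting profile.

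Much less is known for the BO equation. The equation \eqref{prof} is nonlocal, so there is no initial value problem for it and no theory of Painlev\'e transcendents to rely on. Its left-hand side appears as a nonlinear vector field in the decay estimates of \cite{IT}. The closest earlier work is that of Gassot, G\'erard and Miller \cite{GGM2} (see also \cite{GGM3}), who asked what role self-similar solutions play in the region $x=O(t^{1/2})$. They found that, for generic rational data, the solution is smaller there than \eqref{self} by a factor $1/\ln t$, and that its limiting shape solves only the \emph{linearization} of the profile equation. To our knowledge, it has remained open whether \eqref{prof} has any nontrivial bounded solution, even a small one.

Our main result answers this question and describes the possible traces. Put
\begin{equation}\label{Kdef}
K(\gamma):=\max_{\nu\in\R}\,(\gamma-\nu)(e^{2\pi\nu}-1).
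\end{equation}
Observe that $K(0)=0$ and $K(\gamma)>0$ for $\gamma\ne0$.

\begin{theorem}\label{th-main}
{\rm(a)} If $U\neq0$ is a profile, then there are real numbers $b_+<b_-$ such that, as $t\to0^+$, the solution \eqref{self} satisfies
\begin{align}
u(t,x)&\to b_\pm/x&&\text{in distributions on }\{\pm x>0\},\label{trace}\\
u(t,\cdot)/\ln t&\to\tfrac12(b_--b_+)\,\delta&&\text{in distributions on }\R.\label{mass}
\end{align}
{\rm(b)} Given $b_+<b_-$, a profile satisfying \eqref{trace} exists if and only if
\begin{equation}\label{cond}
b_--b_+\ge 2K(b_+).
\end{equation}
If the inequality is strict, then there are at least two such profiles.
\end{theorem}

The scale-invariant distributions for \eqref{BO} are the same as for the mKdV equation, namely $a\delta+b\,\mathrm{p.v.}(1/x)$. By \eqref{mass}, none of them is the trace of a nonzero self-similar solution with bounded profile. Thus the literal analogue of the theorem in \cite{DK} fails for the BO equation.

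The strategy of \cite{DK} does carry over, and we use it for the existence part. The role of the Stokes multipliers is played by one complex number
\begin{equation}\label{strip}
s=\sigma+i\tau,\qquad |\sigma|<\tfrac12,\quad s\neq0,
\end{equation}
which is the exponent of the solution of an RH problem at the origin of the spectral plane. It determines the constants
\begin{equation}\label{conn}
\kappa:=\frac{4\sigma|\sin\pi s|^2}{\sin2\pi\sigma}>0,\qquad
\gamma:=\tau-\frac\kappa2+\frac{\sigma\sinh2\pi\tau}{\sin2\pi\sigma},
\end{equation}
where $\sigma/\sin2\pi\sigma$ is understood as $1/(2\pi)$ for $\sigma=0$.

\begin{theorem}\label{th-asym}
For every $s$ satisfying \eqref{strip}, the equation \eqref{prof} with $\gamma$ given by \eqref{conn} has a bounded real-analytic solution $U_s$ such that, for some $\varphi\in\R$,
\begin{align}
U_s(y)&=\frac\gamma y+O\Big(\frac{\ln y}{y^3}\Big),&&y\to+\infty,\label{as-plus}\\
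U_s(y)&=\sqrt{2\kappa}\,\cos\Big(\frac{y^2}4-2(\gamma+\kappa)\ln|y|+\varphi\Big)+O\Big(\frac{\ln|y|}{|y|}\Big),&&y\to-\infty.\label{as-minus}
\end{align}
Different values of $s$ give different profiles. Furthermore, the solution \eqref{self} satisfies \eqref{trace} with $b_+=\gamma$ and $b_-=\gamma+2\kappa$, and $u(t,\cdot)-\kappa(\ln t)\,\delta$ converges in $\mathcal S'(\R)$ as $t\to0^+$.
\end{theorem}

We do not prove that every nonzero profile is one of the $U_s$, and we do not compute the phase $\varphi$.

The RH problem that we use is a scale-invariant version of the nonlocal problem of Fokas and Ablowitz \cite{FA}; see also \cite{KM,Wu}. These works concern decaying solutions and serve only as motivation, so we prove everything we need directly. Several steps follow known patterns. Solvability comes from the Fredholm alternative and a vanishing lemma, as in \cite{Zhou}. The differential equation is derived by the dressing argument \cite{ZM}, and it involves the linear problem of \cite{BK} and the function $\exp(i\int u)$, familiar from the gauge transformation in \cite{Tao}. For \eqref{as-minus} we split the contour into disjoint branches, as was done for the second Painlev\'e equation in \cite{IK}. The main new ingredient is a flux identity, for which the value of $\kappa$ in \eqref{conn} is exactly what makes the flux through the origin vanish. It gives the vanishing lemma, the reality of the solution and all the estimates. The necessity of \eqref{cond} is proved separately, by means of a linear ordinary differential equation attached to an arbitrary profile.

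\medskip
\noindent\textbf{Outline.} The RH problem is formulated in Section 2. In Section 3 we solve it and derive the profile equation. Theorem \ref{th-asym} is proved in Section 4 and Theorem \ref{th-main} in Section 5. Two auxiliary lemmas are collected in the Appendix.

\medskip
\noindent\textbf{Notation and terminology.} We write $r=|\lambda|$ and $\vt=\lambda\,d/d\lambda$, so that $\vt=r\,d/dr$ on every ray. Rays start at the origin and are oriented towards infinity, and the $(+)$ side of a contour is its left side. The $L^2$ norm on a ray $\Lambda$ is denoted by $\|\cdot\|$, and
\[
\CC_\Lambda f(\lambda):=\frac1{2\pi i}\int_\Lambda\frac{f(\mu)}{\mu-\lambda}\,d\mu .
\]
We use the following standard facts about $\CC=\CC_\Lambda$.
\begin{itemize}
\item[(C1)] The boundary values satisfy $\CC_+-\CC_-=I$. The operator $\CC_-$ is self-adjoint on $L^2(\Lambda)$ and has norm at most one.
\item[(C2)] If $f,\vt f\in L^2(\Lambda)$, then $\CC f$ is continuous up to both sides of $\Lambda\setminus\{0\}$ and $\CC f=O(|\lambda|^{-1/2})$. (By scaling it suffices to take $|\lambda|=1$, where this is the boundedness of the Cauchy integral of an $H^1$ function.)
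\item[(C3)] If $f\in L^2(\Lambda)$ and $f'\in L^2$ away from the origin, then $\CC f\to0$ uniformly as $\lambda\to\infty$. If $f\in L^1(\Lambda)$, then $\lambda\,\CC f\to-\frac1{2\pi i}\int_\Lambda f$ uniformly in closed sectors that avoid $\Lambda$.
\end{itemize}

\section{The RH approach for the profile equation}

In Sections 2--4 the number $s$ is fixed as in \eqref{strip}. Since
\[
\cot\pi s=\frac{\sin2\pi\sigma-i\sinh2\pi\tau}{2|\sin\pi s|^2},
\]
the formulas \eqref{conn} are equivalent to
\begin{equation}\label{char}
s-i\gamma=\frac\kappa2(\cot\pi s+i),\qquad \kappa\,\frac{\sin2\pi\sigma}{\sigma}=4|\sin\pi s|^2 .
\end{equation}
Let $\Gamma$ be the ray $\arg\lambda=\pi/4$ and write $\CC=\CC_\Gamma$. The principal branch $P(\lambda):=(-e^{-i\pi/4}\lambda)^s$ is holomorphic off $\Gamma$. Its boundary values are $P_\pm=e^{\mp i\pi s}r^s$, and its jump is $p:=P_+-P_-=-2i\sin(\pi s)r^s$. The first identity in \eqref{char} says that
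\begin{equation}\label{model}
(\vt-i\gamma)p=-i\kappa P_- .
\end{equation}
Take a smooth function $\chi(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. By (C2), the difference $\CC(\chi p)-P$ is holomorphic near the origin. Let $k_0$ be its value there, and put $W^0:=\CC(\chi p)-k_0$. Then $W^0=P+O(\lambda)$ as $\lambda\to0$. We define
\[
\XX:=\{cW^0+\lambda\,\CC m\ |\ c\in\C,\ m\in L^2(\Gamma)\}.
\]
An element $W$ of $\XX$ has the jump $n:=W_+-W_-=c\chi p+\lambda m$. This determines $c$ and $m$, because $\chi p/\lambda\notin L^2(\Gamma)$. The class $\XX$ is invariant under dilations, since by Liouville's theorem $W^0(\rho\lambda)-\rho^sW^0(\lambda)=\lambda\,\CC m$ for a smooth $m$ with compact support in $\Gamma\setminus\{0\}$.

Given $x\in\C$ and $t>0$, we set
\[
\theta(\lambda):=\lambda x+\lambda^2t,\qquad\omega(\lambda):=\vt\theta=\lambda x+2\lambda^2t .
\]
The RH problem is to find a scalar function $W(\lambda)=W(\lambda;x,t)$ with the following properties.
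\begin{itemize}
\item[(W1)] The function $W$ belongs to $\XX$.
\item[(W2)] Its jump $n$ satisfies, in the sense of distributions on $\Gamma\setminus\{0\}$,
\begin{equation}\label{jump}
\vt n-i(\gamma+\omega)n=-i\kappa W_- .
\end{equation}
\item[(W3)] We have $W(\lambda)\to1$ as $\lambda\to\infty$.
\end{itemize}
A function satisfying (W1) and (W2) will be called \emph{admissible}. Let
\[
\DD:=\{m\in L^2(\Gamma)\ |\ \vt m,\ r^2m\in L^2(\Gamma)\},\qquad
T:=\vt+1-i\omega-i\gamma+i\kappa\,\CC_- .
\]
After division by $\lambda$, the condition \eqref{jump} becomes
\begin{equation}\label{Teq}
Tm=cg,\qquad g:=-\lambda^{-1}\big[(\vt-i\gamma-i\omega)(\chi p)+i\kappa W^0_-\big].
\end{equation}
By \eqref{model} we have $g=O(1+r^\sigma)$ near the origin, and $g=O(1/r)$ at infinity. Hence $g\in L^2(\Gamma)$.

\begin{lemma}\label{lem-adm}
If $W$ is admissible, then $m\in\DD$ and $W$ is continuous up to both sides of $\Gamma\setminus\{0\}$. The jump $n$ is of class $C^1$, belongs to $L^1\cap L^2$ and vanishes at infinity. Furthermore,
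\begin{gather}
W=cP+O(|\lambda|^{1/2}),\qquad\lambda\to0,\label{origin}\\
W=W(\infty)+\CC n,\qquad W(\infty):=-ck_0-\frac1{2\pi i}\int_\Gamma m,\label{infty}
\end{gather}
and $W\to W(\infty)$ uniformly as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{Teq} we have $(\vt+1-i\omega)m\in L^2$, so $m\in\DD$ by Lemma \ref{lem-op}. Now (C2) gives the continuity and \eqref{origin}, and \eqref{jump} shows that $n\in C^1$. Away from the origin $rn$ and $n'$ are square integrable, which gives the remaining properties of $n$. Finally, $\lambda\,\CC m=\CC(\lambda m)-\frac1{2\pi i}\int m$, and we apply (C3).
\end{proof}

We next move the jump to other rays. Let $\Pi$ be the closed half-plane $-3\pi/4\le\arg\lambda\le\pi/4$ without the origin. In $\Pi$ we use the principal branch of $\lambda^{i\gamma}$, and on $\Gamma$ we take $W=W_-$.\begin{lemma}\label{lem-def}
Let $W$ be admissible. Then $n$ extends to a solution of $\vt n-i(\gamma+\omega)n=-i\kappa W$ that is continuous on $\Pi$ and holomorphic in its interior. There is a constant $\phi$ such that
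\begin{equation}\label{split}
n=\phi\,\lambda^{i\gamma}e^{i\theta}+q,\qquad
|q(\lambda)|\le\frac{C}{|\lambda|\,\big(1+\Re(e^{i\pi/4}\lambda)\big)}\quad\text{for }\lambda\in\Pi,\ |\lambda|\ge1 ,
\end{equation}
and $n=O(r^{-2})$ as $r\to\infty$ on the ray $-\Gamma$.

Given a ray $\Lambda$ in $\Pi$, let $W^\Lambda$ be equal to $W+n$ in the sector of $\Pi$ between $\Lambda$ and $\Gamma$, and to $W$ elsewhere. Then $W^\Lambda$ is holomorphic off $\Lambda$ and satisfies \eqref{jump} on $\Lambda$. It also satisfies \eqref{origin}, with $P$ replaced by a multiple of a branch of $\lambda^s$ on $\C\setminus\Lambda$.
\end{lemma}

\begin{proof}
For $N:=\lambda^{-i\gamma}e^{-i\theta}n$, the differential equation reads $N'=-i\kappa\lambda^{-i\gamma-1}e^{-i\theta}W$. We integrate it in $\Pi$, starting from a point of $\Gamma$. The integrand has Gaussian decay in the direction $e^{-i\pi/4}$, so the number
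\begin{equation}\label{phi}
\phi:=N(\lambda)-i\kappa\int_\lambda^{\lambda+\infty e^{-i\pi/4}}\mu^{-i\gamma-1}e^{-i\theta(\mu)}W(\mu)\,d\mu
\end{equation}
does not depend on $\lambda\in\Pi$. For $\mu=\lambda+\rho e^{-i\pi/4}$ we have $|\mu|\ge|\lambda|$ and
\[
|e^{i\theta(\lambda)-i\theta(\mu)}|\le\exp\big(|x|\rho-t\rho^2-2t\rho\Re(e^{i\pi/4}\lambda)\big),
\]
which gives \eqref{split}. On $-\Gamma$ we integrate outwards from $r=1$. For $|\mu|=\rho\le r$ we have $|e^{i\theta(\lambda)-i\theta(\mu)}|\le e^{-(r-\rho)(tr-|x|)}$, and hence $n=O(r^{-2})$.

The function $p$ continues to $\Pi$ as $(e^{-2\pi is}-1)P$. By \eqref{model} and \eqref{origin}, near the origin we have $(\vt-i\gamma-i\omega)(n-cp)=O(r^{1/2})$ in $\Pi$, and $n-cp=O(r^{1/2})$ on $\Gamma$. Integrating along circular arcs, we get $n-cp=O(r^{1/2})$ in $\Pi$. Thus $W+n=ce^{-2\pi is}P+O(r^{1/2})$, and $e^{-2\pi is}P$ is the continuation of $P$ across $\Gamma$ from the $(+)$ side. The remaining claims follow from $W_+=W_-+n$ and Morera's theorem.
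\end{proof}

\section{Solvability of the RH problem on $\Gamma$}

We start with the flux identity. Let $Y$ be holomorphic off a ray $\Lambda$ and continuous up to both sides of $\Lambda\setminus\{0\}$. Assume that its jump $n$ satisfies
\begin{equation}\label{jumpf}
\vt n-i(\gamma+\omega)n=-i\kappa Y_-+f
\end{equation}
with a continuous function $f$. We rotate the variable so that $\Lambda$ becomes $[0,\infty)$, regard $n$, $\omega$ and $f$ as functions of $r$, and put
\[
G(\lambda):=Y(\lambda)\overline{Y(\bar\lambda)},\qquad
J(r):=|n(r)|^2-\kappa\int_0^{2\pi}G(re^{i\alpha})\,d\alpha .
\]

\begin{lemma}\label{lem-flux}
We have
\begin{equation}\label{flux}
rJ'(r)=2\Re(f\bar n)-2(\Im\omega)|n|^2 .
\end{equation}
If $Y=c(-\lambda)^s+O(|\lambda|^{1/2})$ as $\lambda\to0$, then $J(0^+)=0$.
\end{lemma}

\begin{proof}
The function $G$ is holomorphic off $[0,\infty)$, and $G_-=Y_-\overline{Y_+}=\overline{G_+}$. By \eqref{jumpf},
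\[
r(|n|^2)'=-2(\Im\omega)|n|^2+2\kappa\Im G_-+2\Re(f\bar n).
\]
By Cauchy's theorem in a slit annulus,
\[
r\frac d{dr}\int_0^{2\pi}G(re^{i\alpha})\,d\alpha=\frac{G_--G_+}{i}=2\Im G_- .
\]
Subtracting, we obtain \eqref{flux}. Near the origin $G=|c|^2(-\lambda)^{2\sigma}+O(r^{\sigma+1/2})$, so that
\[
J(r)=|c|^2r^{2\sigma}\Big(4|\sin\pi s|^2-\kappa\,\frac{\sin2\pi\sigma}\sigma\Big)+O(r^{\sigma+1/2}).
\]
The bracket vanishes by \eqref{char}, and $\sigma+1/2>0$.
\end{proof}

Let $W$ be admissible. Lemma \ref{lem-flux} applied to $Y=W$ gives
\begin{equation}\label{id1}
\int_\Gamma(\Im\omega)\,|n|^2\,\frac{dr}r=\pi\kappa|W(\infty)|^2 .
\end{equation}
Suppose now that $\Im x\ge0$, and take $Y=W^{\R_+}$. For $\lambda=re^{i\alpha}$ with $0\le\alpha\le\pi/4$ and $r$ large, we have $\Im\theta\ge r\cos\alpha\,\Im x+tr^2\sin\alpha$. By \eqref{split}, the function $Y$ is therefore bounded at infinity and tends to $W(\infty)$ along every ray other than $\R_+$. So the circular integral in $J$ tends to $2\pi|W(\infty)|^2$, and \eqref{split} and Lemma \ref{lem-flux} yield
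\begin{align}
\Im x\int_0^\infty|n|^2\,dr&=\pi\kappa|W(\infty)|^2&&\text{if }\Im x>0,\label{id2}\\
|\phi|^2&=2\pi\kappa|W(\infty)|^2&&\text{if }x\in\R.\label{id3}
\end{align}
For real $x$ one more argument is needed. We state it in a form that allows us to compare different exponents.

\begin{lemma}\label{lem-van}
Let $x\in\R$, and let $W$ be a sum of functions that are admissible for exponents \eqref{strip} with the same values of $\gamma$ and $\kappa$. If $W(\infty)=0$ and $\phi=0$, then $W=0$.
\end{lemma}

\begin{proof}
Let $Y=W^{\R_+}$. We have $W=\CC n=O(1/|\lambda|)$ outside the sector $|\arg\lambda-\pi/4|<\pi/8$, and $n=q=O(1/|\lambda|)$ in $\Pi$. Hence $Y=O(1/|\lambda|)$ outside this sector. Inside it $Y$ is holomorphic and bounded at infinity, so the same estimate holds by the Phragm\'en--Lindel\"of principle. By \eqref{flux} the function $J$ is constant, and it vanishes at infinity. Therefore $J=0$.

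We have $G=O(r^{-2})$ at infinity and $G=O(r^{-1+\varepsilon})$ at the origin, for some $\varepsilon>0$. Thus $I:=\int_0^\infty G(re^{i\alpha})e^{i\alpha}\,dr$ converges and does not depend on $\alpha\in(0,2\pi)$. Integrating $J=0$ in $r$, we obtain
\[
\int_0^\infty|n|^2\,dr=\kappa I\int_0^{2\pi}e^{-i\alpha}\,d\alpha=0 .
\]
So $n=0$ on $\R_+$, hence in $\Pi$, and $W=\CC n=0$.
\end{proof}

\begin{proposition}\label{prop-solv}
Let $\Omega:=\{\Im x\ge0\}\cup\{\Im(e^{i\pi/4}x)\ge0\}$. For $x\in\Omega$ and $t>0$, the only admissible function with $W(\infty)=0$ is zero, and the problem {\rm(W1)--(W3)} has a unique solution. The corresponding pair $(c,m)\in\C\times\DD$ is analytic in $(x,t)$ in a neighborhood of $\Omega\times(0,\infty)$.
\end{proposition}

\begin{proof}
Consider the bounded operator
\[
\C\times\DD\ni(c,m)\mapsto\big(Tm-cg,\ W(\infty)\big)\in L^2(\Gamma)\times\C .
\]
It differs from $(c,m)\mapsto(Tm,c)$ by an operator of finite rank, so it is Fredholm of index zero by Lemma \ref{lem-op}. Its kernel consists of the admissible functions with $W(\infty)=0$. Such a function vanishes by \eqref{id1} if $\Im(e^{i\pi/4}x)\ge0$, because then $\Im\omega>0$ on $\Gamma\setminus\{0\}$. It vanishes by \eqref{id2} if $\Im x>0$, and by \eqref{id3} and Lemma \ref{lem-van} if $x\in\R$. Hence the operator is invertible. It depends affinely on $(x,t)$, so its inverse is analytic.
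\end{proof}

From now on $W$ denotes the solution of (W1)--(W3), and we put
\begin{equation}\label{Fdef}
F(x,t):=\frac1{2\pi i}\int_\Gamma n\,d\lambda=-\lim_{\lambda\to\infty}\lambda\,(W-1),
\end{equation}
where the limit is taken along any ray other than $\Gamma$. We abbreviate $F(x):=F(x,1)$. By \eqref{id3} there is a real-analytic function $\Phi:\R\to\R$ such that $\phi(y,1)=\sqrt{2\pi\kappa}\,e^{i\Phi(y)}$.

\begin{proposition}\label{prop-eq}
The function $U:=\Phi'$ satisfies
\begin{equation}\label{preprof}
U'=2\Re F',\qquad 2\Im F'+\tfrac12\,yU-U^2=\tfrac12\gamma,\qquad y\in\R .
\end{equation}
\end{proposition}

\begin{proof}
In terms of $\Psi:=We^{-i\theta}$, the condition \eqref{jump} reads $(\vt-i\gamma)(\Psi_+-\Psi_-)=-i\kappa\Psi_-$. This is linear and does not involve $x$ or $t$. Therefore the function
\[
Z:=e^{i\theta}\big(i\partial_t+\partial_x^2-2iF_x\big)\Psi=iW_t+W_{xx}-2i\lambda W_x-2iF_xW
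\]
satisfies (W2). It belongs to $\XX$, because $\lambda W_x=\lambda\,\CC n_x$ with $n_x\in L^2(\Gamma)$. Along the ray $-\Gamma$ we have $W\to1$, $W_t\to0$, $W_{xx}\to0$ and $\lambda W_x\to-F_x$. Hence $Z(\infty)=0$, and $Z=0$ by Proposition \ref{prop-solv}. The formula \eqref{phi}, taken at a point of $\Gamma$, expresses $\phi$ linearly through $\Psi$, with coefficients that do not depend on $(x,t)$. Consequently
\begin{equation}\label{schr}
i\phi_t+\phi_{xx}-2iF_x\phi=0 .
\end{equation}
By uniqueness, $W(\lambda;x,t)=W(\lambda t^{1/2};xt^{-1/2},1)$. Hence $\phi(x,t)=t^{i\gamma/2}\phi(xt^{-1/2},1)$, and at $t=1$ the equation \eqref{schr} becomes
\[
\tfrac12(y\Phi'-\gamma)+i\Phi''-(\Phi')^2-2iF'=0 .
\]
Its imaginary and real parts give \eqref{preprof}.
\end{proof}

To pass from \eqref{preprof} to \eqref{prof} we need bounds on $F$, which are the subject of the next section.

\section{Proof of Theorem \ref{th-asym}}

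In this section $t=1$. We first estimate the integral of a jump.

\begin{lemma}\label{lem-int}
Let $Y=Y(\infty)+\CC_\Lambda n$ satisfy \eqref{jumpf}, where $n\in L^1\cap L^2$ vanishes at infinity. Assume that $|Y(\infty)|\le M$ and $|f|\le M\min(r,1)$. The constants below depend only on $M$ and $s$.

{\rm(a)} If $|\omega|\ge r(|x|+r)/M$ for $r\ge\rho>0$, then
\[
\Big|\int_\Lambda n\Big|\le C\Big(\rho^{1/2}\|n\|+\frac{\|n\|}{\rho^{1/2}(|x|+\rho)}+\int_\rho^\infty\frac{dr}{r(|x|+r)}\Big).
\]

{\rm(b)} Assume that $|x|\ge2$ and $\Im\omega\ge r(|x|+r)/M$ for all $r$. Assume also that $Y\to Y(\infty)$ uniformly, and that $Y$ behaves at the origin as in Lemma \ref{lem-flux}. Then $|\int_\Lambda n|\le C|x|^{-1}\ln|x|$.
\end{lemma}

\begin{proof}
(a) Put $\eta(r):=1-\chi(r/\rho)$. The integral of $(1-\eta)n$ is at most $C\rho^{1/2}\|n\|$. In the integral of $\eta n$ we substitute
\[
n=(i\omega)^{-1}\big(rn'-i\gamma n+i\kappa Y_--f\big)
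\]
and integrate by parts. Since $|(r\eta/\omega)'|\le Cr^{-1}(|x|+r)^{-1}$, we get
\[
\Big|\int\eta n\Big|\le C\int_\rho^\infty\frac{1+|n|+|\CC_-n|}{r(|x|+r)}\,dr .
\]
It remains to use the Cauchy--Schwarz inequality and (C1).

(b) Integrating \eqref{flux} over $(0,\infty)$, we obtain
\[
\frac{|x|}M\|n\|^2\le\pi\kappa|Y(\infty)|^2+\|f/r\|\,\|n\|\le C(1+\|n\|).
\]
Thus $\|n\|\le C|x|^{-1/2}$, and we apply (a) with $\rho=1/|x|$.
\end{proof}

\begin{proposition}\label{prop-right}
We have $F(x)=O(|x|^{-1}\ln|x|)$ as $x\to\infty$ in the sector $|\arg x|\le\pi/8$. Moreover, $U=2\Re F$ on $\R$, and $U$ satisfies \eqref{as-plus}.
\end{proposition}

\begin{proof}
For such $x$ we have $\Im\omega\ge r|x|\sin(\pi/8)+2r^2$ on $\Gamma$. So the first claim is Lemma \ref{lem-int}(b) with $Y=W$ and $f=0$. Cauchy's estimate then gives $F'(y)=O(y^{-2}\ln y)$ as $y\to+\infty$. By \eqref{preprof}, the difference $U-2\Re F$ is constant and
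\begin{equation}\label{yU}
yU=\gamma+2U^2-4\Im F' .
\end{equation}
The right-hand side is bounded as $y\to+\infty$. Hence the constant is zero and $U=O(1/y)$. Inserting this in \eqref{yU}, we obtain \eqref{as-plus}.
\end{proof}

On the negative half-line the stationary point of $\theta$ contributes.

\begin{proposition}\label{prop-left}
Let $\Theta(y):=\Phi(y)-y^2/4+\gamma\ln(|y|/2)-\pi/4$. There is $c_-\in\R$ such that, as $y\to-\infty$,
\begin{align}
F(y)&=\sqrt{\kappa/2}\;e^{i\Theta(y)}+O(|y|^{-1}\ln|y|),\label{Fleft}\\
\Phi(y)&=(\gamma+2\kappa)\ln|y|+c_-+O(|y|^{-1}\ln|y|).\label{Phileft}
\end{align}
\end{proposition}

\begin{proof}
Let $x=y\le-2$ and $\lambda_*:=-y/2$. Let $\Gamma_*$ be the line $\lambda=\lambda_*+e^{i\pi/4}\rho$, $\rho\in\R$, oriented by increasing $\rho$. It lies in $\Pi$, it is parallel to $\partial\Pi$, and on it $e^{i\theta}=e^{-iy^2/4-\rho^2}$. With $q$ as in \eqref{split}, we define
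\[
\widehat W:=\begin{cases}
W&\text{outside }\Pi,\\
W+n&\text{in the strip between }\partial\Pi\text{ and }\Gamma_*,\\
W+q&\text{in the rest of }\Pi .
\end{cases}
\]
The function $\widehat W$ has no jump on $\Gamma$. It satisfies \eqref{jump} on $-\Gamma$, and its jump on $\Gamma_*$ is $\phi\lambda^{i\gamma}e^{i\theta}$. Since $e^{i\theta}$ decays in the strip, $\widehat W\to1$ uniformly at infinity. By Lemma \ref{lem-def} and Liouville's theorem,
\begin{equation}\label{hatW}
\widehat W=1+\CC_{-\Gamma}\,n+S,\qquad
S(\lambda):=\frac\phi{2\pi i}\int_{\Gamma_*}\frac{\mu^{i\gamma}e^{i\theta(\mu)}}{\mu-\lambda}\,d\mu .
\end{equation}
We know that $|\phi|=\sqrt{2\pi\kappa}$, and the distance between $\Gamma_*$ and $-\Gamma$ is at least $2^{-1/2}$. So $S$ and $S'$ are bounded on $-\Gamma$, uniformly in $y$. On this ray $\Im\omega=2^{-1/2}|y|r+2r^2$. Hence Lemma \ref{lem-int}(b) applies to
\[
Y=\widehat W-S+S(0),\qquad f=-i\kappa\,(S-S(0)),
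\]
and it gives $\int_{-\Gamma}n=O(|y|^{-1}\ln|y|)$. We compute the limit in \eqref{Fdef} along the ray $\arg\lambda=3\pi/4$, where $\widehat W=W$. By \eqref{hatW},
\[
F(y)=\frac{\phi\,e^{i\pi/4-iy^2/4}}{2\pi i}\int_\R(\lambda_*+e^{i\pi/4}\rho)^{i\gamma}e^{-\rho^2}d\rho+O\Big(\frac{\ln|y|}{|y|}\Big).
\]
The integral equals $\sqrt\pi\,\lambda_*^{i\gamma}+O(1/|y|)$, and \eqref{Fleft} follows.

In particular, $U=\sqrt{2\kappa}\cos\Theta+O(|y|^{-1}\ln|y|)$ and $\Theta'=-y/2+O(1)$. Hence $\cos2\Theta=-y^{-1}(\sin2\Theta)'+O(1/|y|)$, and \eqref{yU} gives
\[
\Phi'-\frac{\gamma+2\kappa}y=-\frac{2\kappa(\sin2\Theta)'}{y^2}-\frac{4\Im F'}y+O\Big(\frac{\ln|y|}{y^2}\Big).
\]
We integrate the first two terms on the right by parts. Since $F$ is bounded on the negative half-line, this proves \eqref{Phileft}.
\end{proof}

\begin{proposition}\label{prop-bdd}
The function $F$ is bounded in the closed upper half-plane.
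\end{proposition}

\begin{proof}
Let $\Im x>0$. By \eqref{split} we have $n=O(r^{-2})$ on $\R_+$, and $W^{\R_+}\to1$ uniformly. Hence $W^{\R_+}=1+\CC_{\R_+}n$ and $F=\frac1{2\pi i}\int_0^\infty n$. By \eqref{id2} and Lemma \ref{lem-int}(a) with $\rho=1+|x|$,
\[
|F(x)|\le C+C(1+|x|)^{1/2}(\Im x)^{-1/2}.
\]
By Propositions \ref{prop-right} and \ref{prop-left}, the function $F$ is bounded on $\R$. For $y\in\R$, we apply the maximum principle to $((x-y)^2-1)F(x)$ in the rectangle $|\Re x-y|\le1$, $0\le\Im x\le1$. This gives $|F(x)|\le C(1+|x|)^{1/2}$ for $0\le\Im x\le1$, and therefore in the whole half-plane. The Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-asym}]
Put $U_s:=U=2\Re F$. Since $F$ is bounded and holomorphic in the upper half-plane, we have $|D|F=-iF'$ on $\R$, and so $|D|U=2\Im F'$. Thus \eqref{preprof} shows that $U_s$ is a real-analytic profile. The relations \eqref{as-plus} and \eqref{as-minus} follow from Propositions \ref{prop-right} and \ref{prop-left}.

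By \eqref{as-plus} and \eqref{Phileft}, we can write $\Phi(y)=b_\pm\ln|y|+c_\pm+R(y)$ for $\pm y>0$. Here $b_+=\gamma$, $b_-=\gamma+2\kappa$, and $R$ is locally integrable and vanishes at infinity. Then $R(xt^{-1/2})\to0$ in $\mathcal S'(\R)$. Since $u=\partial_x[\Phi(xt^{-1/2})]$, we obtain
\[
u(t,\cdot)-\kappa(\ln t)\,\delta\ \to\ \partial_x(b_\pm\ln|x|)+(c_+-c_-)\,\delta\qquad\text{in }\mathcal S'(\R).
\]
In particular, \eqref{trace} holds.

Finally, assume that $U_s=U_{\tilde s}$ with $s\neq\tilde s$, and mark the objects associated with $\tilde s$ by a tilde. By \eqref{as-plus} and \eqref{as-minus}, both exponents give the same $\gamma$ and $\kappa$. The bounded holomorphic functions $F$ and $\tilde F$ have the same real part on $\R$ and vanish at $+\infty$, so $F=\tilde F$. The difference $\Phi-\tilde\Phi$ is constant, and by \eqref{Fleft} this constant belongs to $2\pi\mathbb Z$. Hence $\phi=\tilde\phi$ at $t=1$. Lemma \ref{lem-van}, applied to $W-\tilde W$ at $x=0$, gives $W=\tilde W$. Then $cP=\tilde c\tilde P+O(|\lambda|^{1/2})$ at the origin, which forces $c=0$. By \eqref{Teq} we get $Tm=0$, so $m=0$ by Lemma \ref{lem-op}. Thus $W=0$, which contradicts (W3).
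\end{proof}

\section{Proof of Theorem \ref{th-main}}

In this section $U$ is an arbitrary profile and $\gamma$ is the constant in \eqref{prof}. The function $F$ and the number $\kappa$ will be defined anew. We write $\langle x\rangle:=1+|x|$ and $\ell:=\ln(2+|x|)$.

\begin{lemma}\label{lem-reg}
The profile $U$ is smooth. There is a function $F$, holomorphic in the upper half-plane and smooth up to $\R$, such that $U=2\Re F$ and $|D|U=2\Im F'$ on $\R$, and
\begin{equation}\label{FH}
|F|\le C\ell,\qquad|\HH|\le C\ell^3,\qquad\text{where}\quad\HH:=-iF'+\tfrac12xF-F^2 .
\end{equation}
Moreover, $|F|\le C\ell^3/|x|$ if $\Im x\ge1$ or if $x\in[1,\infty)$.
\end{lemma}

\begin{proof}
The operator $|D|$ is elliptic of order one, and its kernel off the diagonal is $-\pi^{-1}(x-y)^{-2}$. Hence, for a unit interval $I$ and its double $2I$,
\[
\|U\|_{H^{k+1}(I)}\le C_k\big(\||D|U\|_{H^k(2I)}+\|U\|_{L^\infty(\R)}\big).
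\]
By \eqref{prof} and induction, $U$ is smooth and $\|U\|_{H^k(y,y+1)}\le C_k\langle y\rangle^k$. We define
\[
F'(x):=\frac1{2\pi i}\int_\R\frac{U(y)}{(y-x)^2}\,dy .
\]
Then $2\Re F'=U'$ and $2\Im F'=|D|U$ on $\R$, and
\[
|F'|\le C\min(\langle x\rangle^2,1/\Im x),\qquad|F''|\le C\langle x\rangle^3 .
\]
We choose a primitive $F$ with $2\Re F=U$ on $\R$. It is unique up to an imaginary constant. Integrating $F'$ from $i$ up to the height $\langle x\rangle$, then horizontally, and then down to $x$, we find that $|F|\le C\ell$.

On $\R$ we have $U^2=2|F|^2+2\Re F^2$, so \eqref{prof} is equivalent to $\Re\HH=|F|^2+\gamma/4$. In particular $\Re\HH=O(\ell^2)$ on $\R$. All the functions involved grow at most polynomially, so the reflection principle and Liouville's theorem give
\[
\HH'(x)=\frac1{\pi i}\int_\R\frac{\Re\HH(y)}{(y-x)^2}\,dy+iQ(x)
\]
with a real polynomial $Q$. Since $\HH=O(|x|\ell)$ on the imaginary axis, $Q$ is constant. Replacing $F$ by $F+i\beta$ adds $\beta/2$ to $Q$, so we may assume that $Q=0$. Then $|\HH'|\le C\min(\langle x\rangle^3,\ell^2/\Im x)$, and integration along the same path gives $|\HH|\le C\ell^3$.

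If $\Im x\ge1$, the last claim follows from $xF=2(\HH+iF'+F^2)$. If $x\ge1$, we write the definition of $\HH$ as $(Fe^{ix^2/4})'=i(\HH+F^2)e^{ix^2/4}$ and integrate it from $x$ to infinity in the direction $e^{i\pi/4}$.
\end{proof}

\begin{proposition}\label{prop-nec}
The limit $\kappa:=2\lim_{y\to-\infty}|F(y)|^2$ exists and satisfies $\kappa\ge K(\gamma)$. If $\kappa=0$, then $U=0$.
\end{proposition}

\begin{proof}
Fix $\nu\in\R$ and put $\mu:=(\gamma-\nu)/2$. In the closed upper half-plane we consider the equation
\begin{equation}\label{ode}
\psi''-\tfrac i2\,x\psi'-\big(\tfrac\nu2+2iF'\big)\psi=0 ,
\end{equation}
which describes the solutions $t^{i\nu/2}\psi(xt^{-1/2})$ of \eqref{schr}. Since $|F'|\le C\langle x\rangle^2$, all its solutions are $O(e^{C|x|^2})$. On $\R$ we put $h:=\psi'-iU\psi$. Using $2iF'=iU'-|D|U$ and \eqref{prof}, we obtain
\begin{equation}\label{sys}
\psi'=iU\psi+h,\qquad h'=i\big(\tfrac y2-U\big)h-\mu\psi .
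\end{equation}
Therefore $E:=|h|^2+\mu|\psi|^2$ is constant on $\R$. We shall compare its values at $\pm\infty$ for a suitable solution.

\emph{Step 1.} Let $\Sigma:=\{|x|\ge R,\ 3\pi/8\le\arg x\le\pi\}$ with $R$ large. We construct a solution such that
\begin{equation}\label{psi}
\psi=x^{i\nu}(1+o(1)),\qquad\psi'/\psi=iF+O(\ell^3/|x|),\qquad x\to\infty\ \text{ in }\Sigma .
\end{equation}
If we write $v=\psi'/\psi=iF+w$, then \eqref{ode} becomes $w'-\frac i2xw=\frac\nu2-\HH-2iFw-w^2$. So it is enough to solve
\[
w(x)=-\int_x^{x+\infty e^{3\pi i/4}}e^{i(x^2-z^2)/4}\big(\tfrac\nu2-\HH-2iFw-w^2\big)(z)\,dz .
\]
For $z=x+\rho e^{3\pi i/4}$ we have $z\in\Sigma$, and the modulus of the exponential is at most $\exp(-\frac12|x|\rho\cos\frac{3\pi}8-\frac14\rho^2)$. By \eqref{FH}, for large $R$ the right-hand side is a contraction on the set of functions that are continuous on $\Sigma$, holomorphic in its interior and bounded by one. Its fixed point satisfies $w=O(\ell^3/|x|)$.

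Let $\psi:=\exp\int v$. It solves \eqref{ode}, and thus extends to the closed half-plane. By \eqref{ode},
\[
\frac d{dx}\Big[\ln\psi-i\nu\ln x+\frac{2i}x(v-2iF)\Big]=-\frac{2i}xv^2-\frac{2i}{x^2}(v-2iF).
\]
By Lemma \ref{lem-reg}, the right-hand side is $O(\ell^2/|x|)$ in $\Sigma$, and it is $O(\ell^6/|x|^3)$ where $\Im x\ge1$. Hence the bracket has a uniform limit at infinity in $\Sigma$. After multiplying $\psi$ by a constant, we obtain \eqref{psi}.

\emph{Step 2.} We show that $x^{-i\nu}\psi\to1$ uniformly in the closed upper half-plane. For $y\to+\infty$ put $\psi_1:=\psi+2ih/y$ and $h_1:=h+2i\mu\psi/y$. Since $U=O(\ell^3/y)$, the system \eqref{sys} gives
\[
\psi_1'=i\Big(U-\frac{2\mu}y\Big)\psi_1+\varepsilon_1,\qquad
h_1'=i\Big(\frac y2-U+\frac{2\mu}y\Big)h_1+\varepsilon_2,
\]
where $|\varepsilon_j|\le C\ell^3y^{-2}(|\psi_1|+|h_1|)$. The coefficients are purely imaginary and $\ell^3y^{-2}$ is integrable. So $\psi_1$ and $h_1$ are bounded, and $\psi_1\exp(-i\int^y(U-2\mu/y))$ has a limit. The identity \eqref{yU} holds for the present $F$, and integration by parts shows that $\int^\infty(U-\gamma/y)\,dy$ converges. As $\gamma-2\mu=\nu$, the function $y^{-i\nu}\psi(y)$ has a limit as $y\to+\infty$.

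Thus $x^{-i\nu}\psi$ has limits along both sides of the sector $0\le\arg x\le3\pi/8$, and it is $O(e^{C|x|^2})$ at infinity. The opening of the sector is less than $\pi/2$, so the function is bounded at infinity there by the Phragm\'en--Lindel\"of principle. By Lindel\"of's theorem the two limits coincide and the convergence is uniform. Together with \eqref{psi}, this proves the claim.

\emph{Step 3.} As $y\to+\infty$ we have $|\psi|\to1$, and therefore $E\ge\mu$. As $y\to-\infty$ we have $|\psi|^2\to e^{-2\pi\nu}$ and $h=(w-i\bar F)\psi$. Hence $|F|^2+\mu\to Ee^{2\pi\nu}$. So the limit $\kappa$ exists, and
\[
\tfrac12\kappa+\mu=Ee^{2\pi\nu}\ge\mu e^{2\pi\nu},\qquad\text{that is,}\qquad\kappa\ge(\gamma-\nu)(e^{2\pi\nu}-1).
\]
Since $\nu$ is arbitrary, $\kappa\ge K(\gamma)$.

\emph{Step 4.} Assume that $\kappa=0$. Then $K(\gamma)=0$, so $\gamma=0$. For $\nu=0$ we get $\mu=E=0$, hence $h=0$ and $\psi'=iU\psi$ on $\R$. By Step 2, $|\psi|=1$ on $\R$ and $\psi\to1$ uniformly at infinity. By reflection, $\psi$ is a finite Blaschke product. If $z_j$ are its zeros, then
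\[
U(y)=\sum_j\frac{2\Im z_j}{|y-z_j|^2}.
\]
In this case $U^2-|D|U=O(y^{-2})$, whereas $\frac12yU=y^{-1}\sum_j\Im z_j+O(y^{-2})$. By \eqref{prof} there are no zeros, and so $U=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Let $U\ne0$ be a profile. By Proposition \ref{prop-nec} we have $\kappa>0$ and $\kappa\ge K(\gamma)$. With $y=xt^{-1/2}$, the equation \eqref{prof} gives
\[
xu(t,x)=yU(y)=\gamma+4|F(y)|^2+4\Re F(y)^2-4\Im F'(y).
\]
By Lemma \ref{lem-reg}, the function $F^2$ is integrable on the line $\Im x=1$. By Cauchy's theorem, its primitive is therefore $O(\ell^2)$ on $\R$. Thus the last two terms are derivatives in $y$ of functions of size $O(\ell^2)$, and they tend to zero in distributions as $t\to0^+$. The function $|F|^2$ is bounded on $\R$, and its limits at $+\infty$ and $-\infty$ are $0$ and $\kappa/2$. Consequently
\[
xu(t,x)\to\gamma+2\kappa\,\mathbf 1_{\{x<0\}}\qquad\text{in distributions on }\R .
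\]
This proves \eqref{trace} with $b_+=\gamma$ and $b_-=\gamma+2\kappa$, as well as the necessity of \eqref{cond}. By \eqref{self} we also have $t\partial_tu=-\frac12\partial_x(xu)\to\kappa\delta$. Integrating with respect to $\ln t$, we obtain \eqref{mass}.

Conversely, assume that $b_+<b_-$ satisfy \eqref{cond}. Put $\gamma:=b_+$ and $\kappa:=(b_--b_+)/2$. By Lemma \ref{lem-roots} there is an exponent $s$ satisfying \eqref{strip} and \eqref{conn}, and there are two of them if the inequality \eqref{cond} is strict. By Theorem \ref{th-asym}, the corresponding profiles $U_s$ are distinct and satisfy \eqref{trace}.
\end{proof}

\section{Appendix}

We first prove the properties of the operator $T$ that were used in Sections 2--4. The space $\DD$ carries the norm $\|m\|+\|\vt m\|+\|r^2m\|$.

\begin{lemma}\label{lem-op}
Let $t>0$ and $x\in\C$. If $m\in L^2(\Gamma)$ and $(\vt+1-i\omega)m\in L^2(\Gamma)$ in the sense of distributions, then $m\in\DD$. The operator $T:\DD\to L^2(\Gamma)$ is Fredholm of index zero, and it is invertible for $x=0$.
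\end{lemma}

\begin{proof}
On $\Gamma$ we have
\[
A_x:=\vt+1-i\omega=\vt+1+2tr^2-ie^{i\pi/4}xr .
\]
For $m\in C_c^\infty(0,\infty)$, and by density for $m\in\DD$, integration by parts gives
\begin{gather*}
\Re\langle A_0m,m\rangle=\tfrac12\|m\|^2+2t\|rm\|^2,\\
\|A_0m\|^2=\|(\vt+1)m\|^2+4t^2\|r^2m\|^2-2t\|rm\|^2 .
\end{gather*}
Hence $\|m\|_\DD\le C\|A_0m\|$. For $f\in C_c^\infty(0,\infty)$, the function $m=r^{-1}e^{-tr^2}\int_0^re^{t\rho^2}f(\rho)\,d\rho$ belongs to $\DD$ and solves $A_0m=f$. So $A_0:\DD\to L^2$ is invertible.

Multiplication by $r$ is compact from $\DD$ to $L^2$. Indeed, $\DD$ embeds locally into $H^1$, the factor $r$ is small near the origin, and $r/r^2$ is small near infinity. Thus $A_x$ is Fredholm of index zero. The distributional solutions of $A_xm=0$ are the multiples of $e^{i\theta}/r$, which is not square integrable at the origin. Hence $A_x$ is invertible, and the first claim follows.

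By (C1), the operator $B:=i(\kappa\,\CC_--\gamma)$ is bounded and skew-adjoint. For $0\le\varepsilon\le1$ we therefore have $\|m\|\le2\|(A_0+\varepsilon B)m\|$, and so $\|m\|_\DD\le C\|(A_0+\varepsilon B)m\|$. By the method of continuity, $A_0+B$ is invertible. This is the operator $T$ for $x=0$, and for general $x$ the operator $T$ is a compact perturbation of it.
\end{proof}

The last lemma inverts the formulas \eqref{conn}.

\begin{lemma}\label{lem-roots}
Let $\gamma\in\R$ and $\kappa>0$ satisfy $\kappa\ge K(\gamma)$. Then there is a number $s$ satisfying \eqref{strip} and \eqref{conn}. If $\kappa>K(\gamma)$, then there are two such numbers.
\end{lemma}

\begin{proof}
The first identity in \eqref{char} is equivalent to
\[
d(s):=(s-i\gamma)(1-e^{-2\pi is})-i\kappa=0 .
\]
On the lines $\sigma=\pm\frac12$ we have $\Re d=\pm\frac12(1+e^{2\pi\tau})\neq0$. In the strip $|\sigma|\le\frac12$ we have $|d|\to\infty$ as $|\tau|\to\infty$, uniformly for bounded $\kappa$. Hence the number of zeros of $d$ in the strip, counted with multiplicity, does not depend on the real parameter $\kappa$. For $\kappa=0$ it equals two. Observe also that $d(0)\ne0$ for $\kappa>0$, and that
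\[
d(-\bar s)=-\overline{d(s)},\qquad d(i\tau)=i\big[(\gamma-\tau)(e^{2\pi\tau}-1)-\kappa\big].
\]

If $\kappa>K(\gamma)$, then there are no zeros on the imaginary axis. So the zeros are two distinct points $s$ and $-\bar s$ with $\sigma\neq0$. For each of them, the real part of the first identity in \eqref{char} gives the second identity.

If $\kappa=K(\gamma)$, then $d$ has a double zero $s=i\tau\neq0$. The equations $d(s)=d'(s)=0$ give $2\pi\kappa=4\sinh^2\pi\tau$, which is the second identity in \eqref{char} for $\sigma=0$.
\end{proof}

\end{document}
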